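\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\numberwithin{equation}{section}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\La}{\Lambda}
\newcommand{\one}{{\bf 1}}
\newcommand{\sL}{{\cal L}}
\newcommand{\sd}{\mathbin{\triangle}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{defi}{Definition}[section]

\begin{document}

\begin{center}
{\large\bf Local Complexity of Delone Sets and Superpositions of Periodic Sets}
\bigskip\\
(Claude. Autonomous unpublished manuscript)
\bigskip\\
{\em Abstract}
\end{center}

Let $N_X(T)$ be the number of translation classes of patches of radius $T$ in
a Delone set $X\subset\RR^n$ with covering radius $R$. The Period Conjecture of
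Lagarias and Pleasants asserts that $X$ has $j$ independent periods if
$N_X(T)<cT^{n-j+1}$ for all large $T$. It is known to be false for $j\le n-2$.
We prove that it is true up to finite superposition, for all $n$ and $j$. If
$N_X(T)\le (T/100n^3R)^{n-j+1}$ for one value of $T$, then $X$ is the symmetric
difference of finitely many locally finite sets, each with $j$ independent
periods. The exponent is sharp.

Under the same hypothesis the diffraction of $X$ is carried by finitely many
periodic families of planes of dimension at most $n-j$, and the occurrences of
some large patch have $j$ independent periods. Thus a Delone set whose Bragg
peaks are somewhere dense has $N_X(T)>(T/100n^3R)^n$ for every $T$. Every
repetitive counterexample to the conjecture is limit-periodic in $j$ directions.
We also prove that aperiodic local rules in $\RR^3$ force cubic growth of
$N_X(T)$, and that a planar Delone set with no period has at least $cT^2$ patches
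even up to isometry. The last result answers a question of Lagarias and Pleasants.

\section{Introduction}

How few local configurations can an ordered but non-periodic structure have?
For sequences the answer is the theorem of Morse and Hedlund \cite{MH38}: a
two-sided sequence with at most $m$ words of some length $m$ is periodic.
Lagarias and Pleasants \cite{LP02} proved its counterpart for Delone sets in
$\RR^n$, namely that $N_X(T)<T/2R$ for one $T$ makes $X$ an ideal crystal. A
result of this kind for isometry classes of patches had been obtained by
Dolbilin, Lagarias and Senechal \cite{DLS98}. These theorems concern linear
growth, whereas the simplest familiar quasicrystals have $N_X(T)$ of order
$T^n$. For the range in between, Lagarias and Pleasants \cite{LP02,LP03}
proposed the {\em Period Conjecture}: there is a constant $c=c_j(n,r,R)>0$ such
that a Delone set with Delone constants $r,R$ and with $N_X(T)<cT^{n-j+1}$ for
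all large $T$ has $j$ linearly independent periods.

As stated, this fails. Cassaigne \cite{Ca} found, for each $n\ge3$, a
non-periodic subset of $\ZZ^n$ with $o(T^n)$ patches; see
\cite[\S6.2]{HK25}. Products with lattices then give counterexamples for all
$j\le n-2$. This leaves the question of what the bound $cT^{n-j+1}$ does imply.
In this paper we answer it for every $n$ and $j$ and for arbitrary Delone sets.
The bound produces $j$ independent periods in each of finitely many sets whose
superposition is $X$ (Theorem~\ref{main}), and in the set of occurrences of one
large patch (Theorem~\ref{patch}). As in the theorem of Lagarias and Pleasants,
one radius is enough, and the constant involves only $n$ and $R$.

These theorems give the lower bounds that the conjecture was meant to provide.
The patch-counting function is at least of order $T^n$ if the Bragg peaks of
$X$ are somewhere dense, or if $X$ contains no two-sided infinite arithmetic
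progression, or if $X$ is repetitive and has an irreducible non-crystallographic
symmetry. In three dimensions it is also at least of order $T^3$ if $X$ has local
rules that exclude periods (Theorem~\ref{rules}). The conjecture holds as stated
for all cut-and-project sets with Euclidean internal space, whatever the window.
Finally, Lagarias and Pleasants asked whether there is a planar version of the
conjecture for patches counted up to isometry \cite[\S2]{LP02},
\cite[\S2]{LP03}. Theorem~\ref{iso} shows that there is.

The closest earlier work is that of Kari and Szabados \cite{KS20}. They showed
that a word on $\ZZ^n$ with at most $|D|$ patterns of some finite shape $D$ is
annihilated by a product of difference operators, and is a finite sum of
periodic functions. For subsets of a lattice this gives the case $j=1$ of our
decomposition, apart from the bounds on the periods and on the number of terms.
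Herva and Kari \cite{HK25} extended the method to Meyer sets, showing that a
Meyer set with $o(T^n)$ patches has a non-trivial annihilator. We take from these
papers the use of annihilators and the idea that a decomposition should replace
a period. Their dimension count needs a lattice or a Meyer set, and we construct
annihilators by a different, geometric, argument.

For words on $\ZZ^2$, a small quadratic bound forces a period, by work on
Nivat's conjecture due to Epifanio, Koskas and Mignosi \cite{EKM03}, Quas and
Zamboni \cite{QZ04} and Cyr and Kra \cite{CK15}. Kari and Moutot \cite{KM23}
showed that planar local rules of low complexity cannot be aperiodic, and
Theorem~\ref{rules} is a three-dimensional result of that kind. Lenz \cite{Le04}
proved the lower bound $cT^n$ for aperiodic linearly repetitive sets, and the
growth rate for cut-and-project sets with polytopal windows is determined in
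\cite{Ju10,KW21}. Durand and Rigo \cite{DR13} extended the Morse--Hedlund theorem
in another direction, using local periodicity and Presburger arithmetic.

Our proof begins, as do \cite{EKM03,QZ04}, by finding short local periods with
the pigeonhole principle and extending them in the manner of Fine and Wilf
\cite{FW65}. We then sort patches by the number of independent short periods
they have. The main point is that a patch with $k$ such periods repeats along a
lattice of rank $k$ until it meets a slightly larger patch with fewer periods.
Differencing along that lattice therefore leaves only patches with fewer
periods, and induction on $k$ gives the annihilator. The picture resembles the
stratification of a collapsed manifold by local torus actions \cite{CG86},
although nothing from that theory is used.

\section{Statements of results}

Throughout, $n\ge2$ and $B(x;t)$ is the open ball with center $x$ and radius
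$t$. A {\em lattice} is a discrete subgroup of $\RR^n$, of any rank. A
{\em period} of a set $Y$ is a vector $v$ with $Y+v=Y$. A set is {\em locally
finite} if its bounded subsets are finite.

\begin{defi}{\em
A {\em Delone set} $X\subset\RR^n$ has positive packing radius $r$ and finite
covering radius $R$. The {\em $T$-patch} at $x\in X$ is $(X-x)\cap B(0;T)$,
and $N_X(T)$ is the number of different $T$-patches. The radius is regarded as
part of the patch. For a patch $Q$ we write $X_Q$ for the set of points of $X$
at which the patch of that radius is $Q$.
}\end{defi}

For $1\le j\le n$ our basic hypothesis is
\begin{equation}\label{hyp}
N_X(T)\le\Bigl(\frac{T}{100\,n^3R}\Bigr)^{n-j+1}.
\end{equation}

\begin{defi}{\em
Put $\delta_X=\sum_{x\in X}\delta_x$. An {\em autocorrelation} of $X$ is a vague
limit point, as $s\to\infty$, of the measures
$({\rm vol}\,B(0;s))^{-1}\sum_{x,y\in X\cap B(0;s)}\delta_{x-y}$. Its Fourier
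transform is a {\em diffraction measure} of $X$ \cite{Ho95}, and the atoms of
that measure are its {\em Bragg peaks}. For a lattice $L$ of rank $k$ put
$$L^*=\{\xi\in\RR^n:\xi\cdot v\in\ZZ\mbox{ for all }v\in L\}.$$
This is a periodic family of parallel planes of dimension $n-k$.
}\end{defi}

Our main result is the following. The symbol $\sd$ denotes symmetric difference.

\begin{Theorem}\label{main}
Suppose that a Delone set $X\subset\RR^n$ satisfies (\ref{hyp}) for some $T>0$.
Then there are lattices $L_1,\dots,L_m$, with $m\le nN_X(T)$, each of rank at
least $j$ and generated by vectors of length at most $T/20n^2$, with the
following properties.

(i) $X=Y_1\sd\cdots\sd Y_m$, where $Y_i$ is a locally finite set invariant
under a sublattice of finite index in $L_i$.

(ii) $\delta_X=\mu_1+\cdots+\mu_m$, where $\mu_i$ is a translation-bounded pure
point signed measure invariant under $L_i$.

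(iii) Every diffraction measure of $X$ is supported on $L_1^*\cup\cdots\cup L_m^*$.
\end{Theorem}

We show in \S\ref{examples} that the exponent in (\ref{hyp}) cannot be raised and
that one cannot take $m=1$. Part (iii) gives at once a lower bound for the number
of patches in terms of the diffraction pattern.

\begin{Corollary}\label{diff}
If the support of a diffraction measure of $X$ has Hausdorff dimension greater
than $k-1$, where $1\le k\le n$, then $N_X(T)>(T/100n^3R)^k$ for all $T>0$.
This holds with $k=n$ if the Bragg peaks are dense in some non-empty open set.
\end{Corollary}

Our second result finds the periods inside $X$ itself.

\begin{Theorem}\label{patch}
Suppose that $X$ satisfies (\ref{hyp}) for some $T>0$. Then there is a patch $Q$
of $X$, of radius between $T/2$ and $T$, such that $X_Q$ has $j$ independent
periods. In particular $X$ contains a translate of a lattice of rank $j$.
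\end{Theorem}

\begin{Corollary}\label{cut}
Let $\Gamma\subset\RR^n\times\RR^p$ be a lattice that projects injectively to
$\RR^n$, and let $\Omega\subset\RR^p$ be any bounded set. If
$X=\{x:(x,x')\in\Gamma\mbox{ for some }x'\in\Omega\}$ is a Delone set
satisfying (\ref{hyp}) for some $T$, then $X$ has $j$ independent periods.
\end{Corollary}

\begin{defi}{\em
A Delone set $X$ is {\em repetitive} if it has finitely many patches of each
radius and every $X_Q$ is relatively dense. It is {\em limit-periodic along} a
lattice $\La$ if, for every patch $P$, there is an integer $q\ge1$ such that
$X_P$ contains a translate of $q\La$. A {\em point symmetry} of $X$ is an
orthogonal map that permutes the patches of $X$ of each radius.
}\end{defi}

Limit-periodicity is the property that characterizes Toeplitz subshifts among
minimal ones. It is the only way in which a repetitive set can evade the Period
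Conjecture.

\begin{Theorem}\label{limit}
If $X$ is repetitive and satisfies (\ref{hyp}) for arbitrarily large $T$, then
$X$ is limit-periodic along a lattice $\La$ of rank at least $j$. The lattice can
be chosen so that every point symmetry of $X$ preserves $\QQ\La$.
\end{Theorem}

\begin{Corollary}\label{icos}
Let $X$ be repetitive. Suppose that it has a finite group of point symmetries
that acts irreducibly on $\RR^n$ and preserves no lattice of rank $n$, such as
the icosahedral group in $\RR^3$. Then $N_X(T)>(T/100n^3R)^n$ for all large $T$.
\end{Corollary}

The first case in which the conjecture fails is $n=3$, $j=1$. The next theorem
shows that local rules cannot enforce a counterexample there.

\begin{Theorem}\label{rules}
If $X\subset\RR^3$ satisfies $N_X(T)\le(T/2700R)^3$ for some $T>0$, then there
is a Delone set with a non-zero period all of whose $(T/3)$-patches are patches
of $X$.
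\end{Theorem}

Thus, if the $\rho$-patches of $X\subset\RR^3$, taken as local rules, admit no
Delone set with a non-zero period, then $N_X(T)>(T/2700R)^3$ for all $T\ge3\rho$.

Lastly, let $N_X^*(T)$ count the $T$-patches of $X$ up to orthogonal maps. This
can be finite when $N_X(T)$ is not, as happens for the pinwheel tiling.

\begin{Theorem}\label{iso}
If a Delone set $X\subset\RR^2$ satisfies $N_X^*(T)\le10^{-12}\,rT^2/R^3$ for
some $T>0$, then $X$ has a non-zero period.
\end{Theorem}

We have not tried to optimize any of the numerical constants.

\section{Patch-Counts and Local Periods}\label{local}

Fix a length $\ell\ge R$ and put $\sigma=4n\ell$. A vector is {\em short} if its
length is at most $\ell$. We call $v$ a {\em period on} a set $U\subset\RR^n$ if
$$y\in X\iff y+v\in X\qquad\mbox{whenever $y\in U$ and $y+v\in U$.}$$
This depends only on $X\cap U$ and is unchanged when $v$ is replaced by $-v$.
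For $x\in\RR^n$ let $S(x;t)$ be the set of short periods on $B(x;t)$. Let
$L(x;t)$ be the group it generates, $V(x;t)$ its real span, and $d(x;t)$ the
dimension of $V(x;t)$. None of these increases when the ball is replaced by a
ball containing it.

We use the Steinitz lemma in the form proved in \cite{GS80}: finitely many
vectors in $\RR^n$, of length at most 1 and with sum zero, can be ordered so that
every partial sum has length at most $n$.

\begin{Lemma}\label{group}
Every $w\in L(x;t)$ is a period on $B(x;t-2n\ell)$. If $t\ge(2n+3)\ell$, then
$L(x;t)$ is a lattice and $S(x;t)$ is a finite subset of $X-X$.
\end{Lemma}

\paragraph{Proof.}
Let $y$ and $y+w$ lie in $B(x;t-2n\ell)$, and write $w=v_1+\cdots+v_q$ with
$v_i\in S(x;t)$. The vectors $v_i-w/q$ have length at most $2\ell$ and sum zero.
After reordering, each point $y+v_1+\cdots+v_i$ is therefore within $2n\ell$ of
the segment from $y$ to $y+w$, and so lies in $B(x;t)$. Either all of these
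points belong to $X$ or none does. This proves the first assertion.

For the second, take $y\in X$ with $\|y-x\|\le R$. By the first assertion every
short vector of $L(x;t)$ lies in $X-y$, so there are only finitely many.$~~~\Box$

\medskip
The next lemma extends a period without any loss in the directions transverse to
a subspace $W$. This is what allows it to be applied indefinitely often. Write
$W[a]=\{u\in W:\|u\|\le a\}$ and
$$D_W(x;t)=B(x;t)+W[n\ell].$$

\begin{Lemma}\label{extend}
Suppose that $W$ is spanned by $W\cap S(x;t+\sigma)$. If a short vector $v\in W$
is a period on $D_W(x;t)$, then it is a period on $D_W(x;t)+W[\ell]$.
\end{Lemma}

\paragraph{Proof.}
Let $y$ and $y+v$ lie in the larger set, and write $y=z+u$ with $z\in B(x;t)$ and
$u\in W$. Take a basis of $W$ from $S(x;t+\sigma)$. Rounding coordinates gives an
integer combination $w$ of this basis with $\|u+w\|\le n\ell/2$. Since $n\ge2$,
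both $y+w$ and $y+w+v$ lie in $D_W(x;t)$. All four points lie in
$B(x;t+2n\ell)$, on which $w$ is a period by Lemma~\ref{group}. Hence
$$y\in X\iff y+w\in X\iff y+w+v\in X\iff y+v\in X.~~~\Box$$

\begin{Lemma}\label{walk}
Let $x_0,\dots,x_q$ be points with $x_{i+1}-x_i\in W[\ell]$, and suppose that $W$
is spanned by $W\cap S(x_i;t+\sigma)$ for each $i<q$. If a short vector $v\in W$
is a period on $B(x_0;t+n\ell)$, then it is a period on $B(x_q;t)$.
\end{Lemma}

\paragraph{Proof.}
By Lemma~\ref{extend} and induction, $v$ is a period on every $D_W(x_i;t)$.$~~~\Box$

\medskip
From here until the end of \S\ref{three} we take $\ell=T/20n^2$.

\begin{Lemma}\label{count}
If (\ref{hyp}) holds, then $\ell\ge R$ and $d(x;T-\ell)\ge j$ for every
$x\in\RR^n$.
\end{Lemma}

\paragraph{Proof.}
Put $k=n-j+1$ and $q=\lfloor N_X(T)^{1/k}\rfloor$. Then $q\ge1$, and (\ref{hyp})
gives $5nRq\le\ell$. Suppose that $V=V(x;T-\ell)$ has dimension less than $j$,
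and choose orthonormal vectors $e_1,\dots,e_k$ perpendicular to $V$. For each
$a\in\{0,\dots,q\}^k$ choose $y_a\in X$ within $R$ of $x+3R\sum a_ie_i$.

Since $(q+1)^k>N_X(T)$, there are $a\ne b$ such that $y_a$ and $y_b$ have the same
$T$-patch. Both $v=y_b-y_a$ and $y_a-x$ have length at most
$3Rq\sqrt n+2R\le\ell$. So $v$ is a short period on $B(y_a;T)$, which contains
$B(x;T-\ell)$, and hence $v\in V$. But $|v\cdot e_i|\ge R$ whenever
$a_i\ne b_i$, a contradiction.$~~~\Box$

\section{Periodic Patches and Annihilators}\label{levels}

In this section and the next we assume (\ref{hyp}). Define radii
$$t_k=\tfrac12T+(n-k)\sigma\qquad(0\le k\le n).$$
They decrease as $k$ increases, and $T/2\le t_k\le 7T/10<T-\ell$. For a
$t_k$-patch $Q$ write $S(Q)$, $L(Q)$, $V(Q)$ and $d(Q)$ for $S(x;t_k)$, and so on,
where $x$ is any point of $X_Q$. By Lemma~\ref{group}, $L(Q)$ is a lattice.

A {\em patch of level $k$} is a $t_k$-patch $Q$ with $d(Q)\le k$. Every
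$t_n$-patch has level $n$. By Lemma~\ref{count} there are no patches of level
less than $j$.

Let $Q$ have level $k$. Put $W=V(Q)$ and $D=D_W(0;t_k)$, so that
\begin{equation}\label{nest}
B(0;t_k)\subset D\subset D+W[\ell]\subset B(0;t_{k-1}).
\end{equation}
Divide $X_Q$ into {\em classes} according to the set $(X-x)\cap D$. Call
$x\in X_Q$ {\em regular} if $d(x;t_{k-1})\ge k$, and call a class regular if it
contains a regular point. A point of $X_Q$ that is not regular is the center of a
patch of level $k-1$ extending $Q$.

For a class $Z$, let $S_Z$ be the set of short periods on $x+D$, which is the
same for all $x\in Z$. Let $L_Z$ be the group generated by $S_Z$.

\begin{Lemma}\label{key}
If $Z$ is a regular class, then $L_Z$ has rank $k$ and has finite index in
$L(Q)$. If $x\in Z$ is regular and $v\in S_Z$, then $x+v\in Z$.
\end{Lemma}

\paragraph{Proof.}
Let $x\in Z$ be regular. By (\ref{nest}),
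$S(x;t_{k-1})\subset S_Z\subset S(Q)$. The first of these sets spans a space of
dimension at least $k$, and the last a space of dimension at most $k$. So all
three span $W$, which has dimension $k$. This proves the first assertion.

Since $t_{k-1}=t_k+\sigma$, Lemma~\ref{extend} shows that each $v\in S_Z$ is a
period on $x+D+W[\ell]$. This set contains $x+D$ and $x+v+D$. Hence
$(X-x-v)\cap D=(X-x)\cap D$, and so $x+v\in Z$.$~~~\Box$

\paragraph{Proof of Theorem~\ref{patch}.}
Let $Q$ be a patch whose level $k$ is as small as possible. Then $k\ge j$, and
every point of $X_Q$ is regular. By Lemma~\ref{key} each class $Z$ is invariant
under $L_Z$. There are finitely many classes, so $X_Q$ is invariant under the
intersection of the $L_Z$. This has finite index in $L(Q)$, and so has rank
$k$.$~~~\Box$

\paragraph{Proof of Corollary~\ref{cut}.}
By Theorem~\ref{patch}, $X\supset x+L$ for some lattice $L$ of rank $j$. Let
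$v\in L$, and let $(x,x')$ and $(v,v')$ be the corresponding points of $\Gamma$.
Then $x'+qv'\in\Omega$ for all integers $q$. As $\Omega$ is bounded, $v'=0$, and
therefore $X+v=X$.$~~~\Box$

\medskip
We now treat the higher levels. Let $\sL$ be the set of the lattices $L_Z$, for
all regular classes $Z$ at all levels. At level $k$ the class of $x$ is determined
by its $t_{k-1}$-patch. So each level has at most $N_X(T)$ classes, and
$|\sL|\le nN_X(T)$. Each member of $\sL$ has rank at least $j$ and is generated by
short vectors.

For a function $f$ on $\RR^n$ put $\tau_vf(x)=f(x+v)$ and $\Delta_v=\tau_v-1$.
Say that a list of lattices $(K_1,\dots,K_M)$, with repetitions allowed,
{\em annihilates} $f$ if
$$\Delta_{v_1}\cdots\Delta_{v_M}f=0\qquad
\mbox{for all $v_1\in K_1,\dots,v_M\in K_M$.}$$
The empty list annihilates only the zero function. Since
$\Delta_{v+w}=\tau_w\Delta_v+\Delta_w$, it is enough to test $v_i$ in a symmetric
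generating set of $K_i$. The order of the list is immaterial, and adding
lattices to it preserves the property.

\begin{Proposition}\label{ann}
If $Q$ is a patch of level $k$, then the indicator function $\one_{X_Q}$ is
annihilated by a finite list of lattices that belong to $\sL$ and are contained
in $L(Q)$.
\end{Proposition}

\paragraph{Proof.}
We use induction on $k$, the assertion being vacuous for $k<j$. Each patch $Q'$
of level $k-1$ that extends $Q$ has $L(Q')\subset L(Q)$. Concatenate the lists of
these finitely many patches into a list ${\cal K}$. Then ${\cal K}$ annihilates
every translate of $\one_E$ whenever $E$ is a union of such sets $X_{Q'}$. In
particular it annihilates $\one_Z$ for each class $Z$ that is not regular.

Now let $Z$ be a regular class. For $v\in S_Z$ put
$$E_v=\{x\in Z:x+v\notin Z\}.$$
By (\ref{nest}), membership of $E_v$ depends only on the $t_{k-1}$-patch at $x$.
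By Lemma~\ref{key}, $E_v$ has no regular points. So $E_v$ is a union of sets
$X_{Q'}$ as above. Since
$$\Delta_v\one_Z=\tau_v\one_{E_{-v}}-\one_{E_v},$$
the list ${\cal K}$ annihilates $\Delta_v\one_Z$ for all $v\in S_Z$. Hence
${\cal K}$ followed by $L_Z$ annihilates $\one_Z$. Appending to ${\cal K}$ the
lattices $L_Z$ of all the regular classes in $X_Q$ gives the required
list.$~~~\Box$

\section{Superpositions of Periodic Sets}

We prove Theorem~\ref{main} with $\{L_1,\dots,L_m\}=\sL$. The set $X$ is the
disjoint union of the finitely many sets $X_Q$ with $Q$ a $t_n$-patch. So
Proposition~\ref{ann} also gives a list $(K_1,\dots,K_M)$ from $\sL$ that
annihilates $\one_X$.

\paragraph{Proof of Theorem~\ref{main}(i).}
It is enough to decompose each $X_Q$, since terms belonging to the same member
of $\sL$ can then be combined. Fix a $t_n$-patch $Q$, and put $\La=L(Q)$. Number
$\sL$ so that $L_1,\dots,L_p$ are its members contained in $\La$.

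Let $A=\FF_2[\La]$ be the group algebra, with basis $\tau_\lambda$
$(\lambda\in\La)$. It is a Noetherian ring. For a sublattice $K$ let $I(K)$ be the
ideal generated by the $\Delta_v$ with $v\in K$. By Proposition~\ref{ann}, the
reduction of $\one_{X_Q}$ modulo 2 is annihilated by an ideal $J$ that is a
product of ideals $I(L_i)$, $i\le p$, with repetitions.

Write $J$ as a finite intersection of primary ideals. The radical of each of them
is a prime containing $J$, and so contains some $I(L_i)$. In characteristic 2 we
have $\Delta_v^{2^a}=\Delta_{2^av}$. Hence, for a large enough $a$, each primary
component contains one of the ideals $I_i=I(2^aL_i)$, and
$$I_1\cap\cdots\cap I_p\subset J.$$
The intersection on the left is the kernel of the diagonal map
$$\iota:A\longrightarrow F=\bigoplus_{i=1}^pA/I_i.$$

Let $C$ be a coset of $\La$ in $\RR^n$ that meets $X_Q$, and let $c$ be a point of
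$C$ of least norm. The rule $f_C(\tau_\lambda)=\one_{X_Q}(c+\lambda)$ defines an
$\FF_2$-linear functional on $A$ that vanishes on $J$. It therefore defines a
functional on $\iota(A)$, which can be extended to $F$. An extension is the same
thing as a decomposition
\begin{equation}\label{split}
\one_{X_Q}(c+\lambda)\equiv\sum_{i=1}^pf_{C,i}(\lambda)\pmod2
\qquad(\lambda\in\La)
\end{equation}
in which $f_{C,i}$ is invariant under $2^aL_i$.

Infinitely many cosets may occur, so the extensions have to be chosen with some
care. For an integer $\rho\ge1$ let $F_\rho\subset F$ be spanned by the images, in
each of the summands, of the $\tau_\lambda$ with $\|\lambda\|\le\rho$. The set
$\iota(A)\cap F_\rho$ is finite. So it lies in the span of the
$\iota(\tau_\lambda)$ with $\|\lambda\|\le\phi(\rho)$, for some increasing function
$\phi(\rho)\ge\rho$ that does not depend on $C$. If
\begin{equation}\label{far}
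c+\lambda\notin X_Q\quad
\mbox{for all $\lambda\in\La$ with $\|\lambda\|\le\phi(\rho)$},
\end{equation}
then $f_C$ vanishes on $\iota(A)\cap F_\rho$, and so has an extension that
vanishes on $F_\rho$. Choose such an extension for the largest $\rho$ satisfying
(\ref{far}). If there is no such $\rho$, choose any extension.

Let $Y_i$ consist of the points $c+\lambda$ with $f_{C,i}(\lambda)=1$, over all
these cosets $C$. It is invariant under $2^aL_i$, and (\ref{split}) gives
$X_Q=Y_1\sd\cdots\sd Y_p$.

To see that $Y_i$ is locally finite, let $s\ge1$ be an integer and suppose that
$c+\lambda\in Y_i$ has norm at most $s$. Then $\|c\|\le s$ and
$\|\lambda\|\le2s$, so (\ref{far}) fails for $\rho=2s$. Thus $C$ contains a point
of $X$ of norm at most $s+\phi(2s)$. Only finitely many cosets do so, and each of
them is locally finite.$~~~\Box$

\paragraph{Proof of Theorem~\ref{main}(ii).}
We use a standard averaging argument; compare \cite{LR90}. Consider real functions
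on $\RR^n$ for which $\|f\|=\sup_x\sum_{y\in B(x;1)}|f(y)|$ is finite. These are
the translation-bounded pure point signed measures, and $\one_X$ is one of them.

Suppose that $(K_1,\dots,K_M)$ annihilates such a function $f$. Fix a
translation-invariant mean on the abelian group $K_1$, and let ${\cal A}f(x)$ be
the mean of $f(x+v)$ over $v\in K_1$. Then ${\cal A}f$ is $K_1$-invariant,
$\|{\cal A}f\|\le\|f\|$, and ${\cal A}$ commutes with translations. For any
$\Pi=\Delta_{v_2}\cdots\Delta_{v_M}$ with $v_i\in K_i$, the function $\Pi f$ is
$K_1$-invariant. Hence $\Pi{\cal A}f={\cal A}\Pi f=\Pi f$, and
$(K_2,\dots,K_M)$ annihilates $f-{\cal A}f$. By induction $f$ is a sum of
$K_i$-invariant functions of finite norm. Apply this to $\one_X$, and collect the
terms that belong to the same lattice.$~~~\Box$

\paragraph{Proof of Theorem~\ref{main}(iii).}
Let $\xi_0$ lie in none of the sets $L_i^*$. Choose $v_i\in K_i$ with
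$\xi_0\cdot v_i\notin\ZZ$, and put $\Pi=\Delta_{v_1}\cdots\Delta_{v_M}$. Since
$\Pi\delta_X=0$, the measure $\Pi\delta_{X\cap B(0;s)}$ is carried by a spherical
shell of bounded thickness, and has total variation $O(s^{n-1})$. Its convolution
with $\delta_{-(X\cap B(0;s))}$ therefore has variation $O(s^{n-1})$ on each
compact set. It follows that $\Pi\gamma=0$ for every autocorrelation $\gamma$.
Taking Fourier transforms gives
$$\prod_{i=1}^M\bigl(e^{2\pi\sqrt{-1}\,\xi\cdot v_i}-1\bigr)\,\hat\gamma=0.$$
The product is non-zero near $\xi_0$, so $\hat\gamma$ vanishes there.$~~~\Box$

\section{Repetitivity and Limit-Periodicity}

The periods given by Theorem~\ref{patch} may point in different directions at
different radii. Repetitivity allows us to add them together.

\paragraph{Proof of Theorem~\ref{limit}.}
Let $U_t$ be the $\QQ$-span of the periods of all the sets $X_Q$ with $Q$ of radius
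at least $t$. These spaces decrease as $t$ increases. By Theorem~\ref{patch}, the
real span of each has dimension at least $j$.

Fix a patch $P$. Consider the triples consisting of a patch $Q$, a vector $y$ and
a subgroup $L\subset\RR^n$ such that
$$X_Q+y+L\subset X_P.$$
One such triple is $(P,0,\{0\})$. In each of them $L$ is a lattice, because $X_P$
is uniformly discrete. Choose a triple in which $L$ has the largest possible rank.

By repetitivity there is a $t$ such that every patch $Q'$ of radius at least $t$
contains a copy of $Q$, that is, $X_{Q'}+y'\subset X_Q$ for some $y'$. If $L'$ is
the group of periods of $X_{Q'}$, then
$$X_{Q'}+(y'+y)+(L'+L)\subset X_P.$$
Maximality of the rank gives $L'\subset\QQ L$. Hence $U_t\subset\QQ L$.

In particular $U_t$ is finite-dimensional for large $t$, so it is eventually equal
to a fixed space $U$. Let $\La$ be the group generated by a $\QQ$-basis of $U$. For
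each $P$ we have found a lattice $L$ such that $U\subset\QQ L$ and $X_P$ contains a
translate of $L$. Then $q\La\subset L$ for some $q\ge1$. So $\La$ is a lattice, its
rank is at least $j$, and $X$ is limit-periodic along it.

Finally, let $Q$ have radius $t$. A vector $v$ is a period of $X_Q$ exactly when
every patch of radius $t+\|v\|$ that extends $Q$ also shows $Q$ at $v$ and at $-v$.
So a point symmetry $g$ carries the periods of $X_Q$ to those of $X_{gQ}$. It
therefore preserves each $U_t$, and hence $U=\QQ\La$.$~~~\Box$

\paragraph{Proof of Corollary~\ref{icos}.}
Otherwise Theorem~\ref{limit} applies with $j=1$. The real span of $\La$ is
non-zero and invariant under the group $G$, so it is $\RR^n$. Then
$\sum_{g\in G}g\La$ is a finitely generated subgroup of $\QQ\La$, and is a
$G$-invariant lattice of rank $n$. This contradicts the hypothesis.$~~~\Box$

\section{Local Rules in Three Dimensions}\label{three}

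We first prove two lemmas which hold for any $\ell\ge R$, and which will be used
again in \S\ref{plane}.

\begin{Lemma}\label{line}
Let $s\ge2\sigma$, and let $W$ be a one-dimensional subspace that contains only
finitely many short vectors of $X-X$. If $S(x;s)$ contains a non-zero vector of
$W$ for every $x\in\RR^n$, then $X$ has a non-zero period.
\end{Lemma}

\paragraph{Proof.}
Choose such a vector $v_x$ for each $x$. If $\|x-y\|\le\ell$, then $v_x$ and $v_y$
both lie in the lattice $L(x;s-\ell)$, so their ratio is rational. Thus all the
$v_x$ are rational multiples of one another. By Lemma~\ref{group} they take only
finitely many values, so they have a common non-zero integer multiple $w$.

By Lemma~\ref{walk}, $v_x$ is a period on $B(y;s-\sigma)$ for every $y\in x+W$.
Hence $X\cap(x+W)$ is invariant under $v_x$, and so under $w$. As $x$ is
arbitrary, $X+w=X$.$~~~\Box$

\medskip
Given a radius $s$, call a point $x$ {\em flat} if $H=V(x;s)$ has dimension 2 and
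$V(y;s)=H$ for every $y\in x+H$.

\begin{Lemma}\label{axes}
Let $s\ge3\sigma$. Suppose that $d(y;s+\sigma)\ge1$ and $d(y;s-\ell)\le2$ for all
$y\in\RR^n$. Then one can assign to each point $x$ that is not flat a
one-dimensional subspace $W(x)$ so that

(a) $S(x;s-\sigma)$ contains a non-zero vector of $W(x)$, and

(b) $W(x)=W(y)$ whenever $x$ and $y$ are not flat and $\|x-y\|\le\ell$.
\end{Lemma}

\paragraph{Proof.}
If $W=V(x;s)$ has dimension 1, call the line $x+W$ an {\em axis}. We first show
that two axes which come within $\ell$ of each other are parallel.

Take a non-zero $v\in S(x;s+\sigma)$. It lies in $W$. Put $D=D_W(0;s)$, and suppose
that $(X-z)\cap D=(X-x)\cap D$ for some $z$. Then $v$ is a period on $z+D$. Also
$V(z;s)=W$, and so $V(z;s+\sigma)=W$. By Lemma~\ref{extend} the points $z\pm v$
have the same property as $z$. By induction, $V(x+qv;s)=W$ for all integers $q$.
A point $y$ within $\ell$ of the axis is within $2\ell$ of some $x+qv$, so
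$V(y;s+\sigma)=W$. This determines $W$ from $y$, and proves the claim.

Next, $B(x;s-\ell)\subset B(y;s)$ when $\|x-y\|\le\ell$. So the hypothesis gives
\begin{equation}\label{near}
V(y;s)\subset V(x;s)\qquad\mbox{if $d(x;s)=2$ and $\|x-y\|\le\ell$.}
\end{equation}

To each point $x$ that is not flat we attach an axis contained in $x+V(x;s)$, and
we let $W(x)$ be its direction. If $d(x;s)=1$ we take $x+V(x;s)$ itself, and (a)
is clear. Otherwise put $H=V(x;s)$. Move from $x$ by short steps within $x+H$ to
a point where $V(\,\cdot\,;s)\ne H$, and stop at the first such point $z$. By
(\ref{near}), $V(z;s)$ is a line in $H$, and we take the axis $z+V(z;s)$. A
non-zero vector of $S(z;s)$ is a period on the ball of radius $s-\ell$ about the
previous point of the path. Lemma~\ref{walk}, applied to $H$ and the reversed path,
shows that it lies in $S(x;s-\sigma)$. This proves (a).

For (b), if $d(x;s)=d(y;s)=1$ then the two axes come within $\ell$. Otherwise we
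may assume that $H=V(x;s)$ has dimension 2. By (\ref{near}) the axes lie in the
planes $x+H$ and $y+H$, which are at most $\ell$ apart. If they were not parallel
they would come within $\ell$ of each other, which we have excluded.$~~~\Box$

\paragraph{Proof of Theorem~\ref{rules}.}
The hypothesis is (\ref{hyp}) with $n=3$ and $j=1$. Here $T=180\ell$ and
$\sigma=12\ell$, and we take $s=90\ell$. By Lemma~\ref{count},
$d(y;s+\sigma)\ge1$ for all $y$. We shall find a set $Y$ with a non-zero period such
that every ball of radius $76\ell>T/3$ meets $Y$ in a translate of the way some
such ball meets $X$. Such a set is a Delone set, and proves the theorem. There are
three cases.

{\em Case 1: $d(x;s-\ell)=3$ for some $x$.} Put $L=L(x;s-\ell)$ and
$B=B(x;83\ell)$, and let $Y=(X\cap B)+L$. By Lemma~\ref{group}, $Y\cap B=X\cap B$.
Every point of space is within $2\ell$ of $x+L$. So every ball of radius $76\ell$
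can be moved into $B$ by a period of $Y$.

In the other two cases $d(x;s-\ell)\le2$ for all $x$, and Lemma~\ref{axes} applies.

{\em Case 2: there are arbitrarily large balls with no flat point.} On each of
these balls $W(x)$ is constant. It is spanned by one of the finitely many short
vectors of $X-X$, so we may assume that it is the same line $W$ for all the balls.
Let $x_i\in X$ be within $R$ of the center of the $i$th ball.

The set $X$ has finitely many patches of every radius. Indeed, two points of $X$ at
distance at most $t$ are joined by a chain of at most $t/R+1$ steps in $X$, each of
length at most $3R<T$, and only finitely many such steps are available. So a
subsequence of the sets $X-x_i$ is eventually constant on every ball. Its limit
$Y$ agrees on every ball with a translate of $X$. By Lemma~\ref{axes}(a), $Y$
satisfies the hypotheses of Lemma~\ref{line} with radius $s-\sigma$, and so has a
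non-zero period.

{\em Case 3: the flat points are relatively dense.} The planes $x+V(x;s)$ through
the flat points are all parallel, since at a common point $y$ both directions
would equal $V(y;s)$. Let $H$ be their direction, and let $\Sigma$ be the open slab
of points at distance less than $76\ell$ from $H$.

Let $x$ be flat, and take $x'\in X$ within $R$ of $x$. By Lemma~\ref{walk}, each
vector of $S(x;s)$ is a period on $B(y;78\ell)$ for every $y\in x+H$. Hence
$(X-x')\cap\Sigma$ is invariant under two independent short vectors of
$H\cap(X-X)$. It is determined by these vectors and by the $T$-patch at $x'$, so it
has only finitely many possible values.

There are therefore $x',x''\in X$ with $(X-x')\cap\Sigma=(X-x'')\cap\Sigma$ whose
heights above $H$ differ by some $b>76\ell$. Measure height $h$ so that $h(x')=0$
and $h(x'')=b$, and put
$$Y=\bigl(X\cap\{0\le h<b\}\bigr)+\ZZ\,(x''-x').$$
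Then $Y$ agrees with $X$ on the region $-76\ell<h<b+76\ell$. Every ball of radius
$76\ell$ can be moved into this region by a period of $Y$.$~~~\Box$

\section{Isometry Patch-Counts in the Plane}\label{plane}

When patches are counted up to isometry, the pigeonhole principle gives local
symmetries that may be rotations through small angles about distant centers. We
exclude these by a commutator argument of the kind used for Bieberbach's theorem.

\paragraph{Proof of Theorem~\ref{iso}.}
Take $\ell=T/100$, so that $\sigma=8\ell$, and put $\eta=r/1000R$. Cut each of the
two circles that form $O(2)$ into $K\le7000R/r$ arcs of length at most $\eta$.
Write the $T$-patch at each $y\in X$ as $A_yP$, where $A_y\in O(2)$ and $P$ is one
of $N_X^*(T)$ representatives. The patch $P$ and the arc containing $A_y$ sort the
points of $X$ into at most $2KN_X^*(T)$ kinds. By hypothesis the integer
$q=\lfloor(2KN_X^*(T))^{1/2}\rfloor$ satisfies $1\le q\le T/5600R$. In particular
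$\ell\ge R$.

Given $x\in\RR^2$, choose a point of $X$ within $R$ of each point of the grid
$x+3R\{0,\dots,q\}^2$. These $(q+1)^2$ points are distinct. They lie within
$7Rq\le T/800$ of $x$ and of one another. Two of them, $y$ and $y'$, are of the same
kind. Put
$$g_x(z)=y'+A_{y'}A_y^{-1}(z-y).$$
This is a direct isometry other than the identity, with rotation angle at most
$\eta$ in absolute value. Both $g_x$ and its inverse move each point of $B(x;T)$ by
at most $\ell/4$, and
\begin{equation}\label{sym}
z\in X\iff g_x^{\pm1}z\in X\qquad\mbox{for $z\in B(x;99\ell)$.}
\end{equation}

We claim that $g_x$ and $g_{x'}$ commute when $\|x-x'\|\le\ell$. Their commutator is
a translation by a short vector $u$, and four applications of (\ref{sym}) show that
$u\in S(x;96\ell)$. Suppose that $u\ne0$. Then one of the two isometries, say $g$,
has linear part $A\ne1$. Conjugating a translation by $g$ and using (\ref{sym})
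gives
$$A\,S(x;t+\ell)\subset S(x;t)\qquad(t\le95\ell).$$
So $S(x;95\ell)$ contains the independent vectors $u$ and $Au$. Lemma~\ref{extend},
with $W=\RR^2$ and $t=48\ell$, now gives $S(x;50\ell)=S(x;51\ell)$. Hence $A$ maps
the non-zero lattice $L(x;50\ell)$ into itself. But a shortest non-zero vector $v$
of this lattice has $0<\|Av-v\|<\|v\|$. This contradiction proves the claim.

If some $g_x$ is a rotation with center $o$, then the claim shows, step by step,
that every $g_x$ is a rotation with center $o$. Take $z\in X$ with
$R\le\|z-o\|\le3R$. Then $g_oz\in X$ and $0<\|g_oz-z\|\le3R\eta<2r$, which is
impossible. So every $g_x$ is a translation, and $d(x;99\ell)\ge1$ for all $x$.

Now take $s=50\ell$. If some point is flat, then $d(y;s)=2$ for all $y$. By
Lemma~\ref{walk}, each vector of $S(0;s)$ is then a period of $X$. If no point is
flat, then by Lemma~\ref{axes} there is one line $W$ such that every
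$S(x;s-\sigma)$ contains a non-zero vector of $W$. The short vectors of $X-X$ have
finitely many lengths, because $N_X^*(T)$ is finite. So finitely many of them lie
in $W$, and Lemma~\ref{line} gives a non-zero period.$~~~\Box$

\section{Sets of Low Patch Complexity}\label{examples}

We end with examples that show the limits of these results.

{\em The exponent.} Let $E=\{0\}^{n-j+1}\times\ZZ^{j-1}$ and $X=\ZZ^n\setminus E$.
Then $N_X(T)=O(T^{n-j+1})$. Suppose that $X$ were a finite symmetric difference of
sets with $j$ independent periods. Then so would be $E=\ZZ^n\sd X$. Choose for each
term a period $v_i$ outside the span of $E$. After changing signs, there is a linear
functional that vanishes on $E$ and is positive on every $v_i$. The function
$\prod_i\Delta_{v_i}\one_E$ then takes the value $\pm1$ at the origin, although it
should vanish modulo 2. So the exponent in Theorem~\ref{main} is best possible for
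every $n$ and $j$.

{\em Superposition.} A well-known example is obtained by removing from $\ZZ^3$ the
two skew lines $\ZZ e_1$ and $\ZZ e_2+be_3$, where $b>2T$ is an integer. This set
has $O(T^2)$ patches of radius $T$ and has no non-zero period. It is the symmetric
difference of $\ZZ^3$ and the two lines. Cassaigne's examples \cite{Ca} show that
more than one term may be needed even when (\ref{hyp}) holds for all large $T$.

{\em Limit-periodicity.} For $n\ge3$, the aperiodic repetitive sets of
\cite[Theorem~2.2]{LP03} satisfy (\ref{hyp}) with $j=1$ for arbitrarily large $T$.
So ``limit-periodic'' cannot be replaced by ``periodic'' in Theorem~\ref{limit}.

{\em Isometries.} Theorem~\ref{iso} does not extend to $n\ge3$, where there are
aperiodic sets with $N_X^*(T)=O(T^{1+\epsilon})$; see \cite[\S2]{LP02}.

If $X$ lies in a lattice, then the sets $Y_i$ constructed for
Theorem~\ref{main}(i) lie in the same lattice. In general our proof shows only
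that they are locally finite.

\medskip
\noindent{\em Question. Can the sets $Y_i$ in Theorem~\ref{main}(i) always be
chosen to be uniformly discrete?}

\end{document}
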